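# Node-weighted ATSP from one assignment problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Svensson (2015) proved that the Held–Karp relaxation of node-weighted ATSP has integrality gap at most 15, and that a tour of cost at most $27+\varepsilon$ times the LP value can be found in polynomial time. We give a one-page proof with both constants replaced by 4. The algorithm repeatedly deletes a longest shortest path from a strongly connected component, and then solves one assignment problem. The analysis uses only the classical theorems of Euler and Kőnig. Combined with two known results, the same argument gives ratio 11 for general ATSP.

## 1. Introduction

Let $G=(V,E)$ be a strongly connected digraph with $n\ge2$ vertices and edge costs $w\ge0$. Costs are counted with multiplicity, and algorithmic statements assume rational data. A *tour* is a multiset of edges that is Eulerian and connects all of $V$. Equivalently, it is a closed walk visiting every vertex.

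Write $\delta^+(S)$ and $\delta^-(S)$ for the sets of edges leaving and entering $S$. The Held–Karp value is

$$
\mathrm{LP}=\min\Big\{\sum_e w(e)x_e:\ x\ge0,\ \ x(\delta^+(v))=x(\delta^-(v))\ \ (v\in V),\ \ x(\delta^+(S))\ge1\ \ (\emptyset\ne S\subsetneq V)\Big\}.
$$

The instance is *node-weighted* if there is $f:V\to\mathbb R_{\ge0}$ with $w(u,v)=f(u)$ for every edge $(u,v)$. Since $x(\delta^+(v))\ge1$ for every $v$, such instances satisfy $f(V)\le\mathrm{LP}$.

### Previous results

The main theorem of Svensson [1, Theorem 1.1] states that every node-weighted instance has a tour of cost at most $15\,\mathrm{LP}$, and that a tour of cost at most $(27+\varepsilon)\mathrm{LP}$ can be found in polynomial time. He remarks that 15 can be lowered to 13.

For unit weights, Traub and Vygen [4, Chapter 6] streamlined his proof and obtained $8+\varepsilon$. Vygen [5] improved this to $3+2\sqrt2+\varepsilon\approx5.83$. Köhne, Traub and Vygen [7] showed that unit weights and node weights are almost equivalent, and that the gap is at least 2 even for unit weights.

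For general costs, Svensson, Tarnawski and Végh [2] obtained ratio 506. This was improved to $22+\varepsilon$ [3], to $17+\varepsilon$ [4], to below $14.7$ [5], and to about $12.26$ by Hajiaghayi and Yun [6]. As noted in [6], a recent construction of strong thin trees [10] gives another route to a constant, but that constant is unspecified.

The explicit upper bounds above all rest on Svensson's algorithm. The simplest versions we know [4, 5] have four ingredients:

1. an LP-rounding subroutine with a cost guarantee for each connected component of its output;
2. an initial partition into cheap subtours;
3. a merging procedure that calls the subroutine repeatedly and is analysed by two charging arguments;
4. a rule for restarting from a better partition, with a potential function that bounds the number of restarts.

### What is new

**Theorem 1.** *For every node-weighted instance, a tour of cost at most*

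$$\mathrm{LP}+3f(V)\ \le\ 4\,\mathrm{LP}$$

*can be found in strongly polynomial time. In particular, the integrality gap is at most 4.*

This implies both assertions of Svensson's theorem. It also improves the best previous bound, even for unit weights. **Section 2 is the whole proof.** It uses none of the four ingredients above, and the algorithm never solves the LP.

Section 3 is a by-product: ratio 11 for general ATSP. Svensson derived his theorem from a general reduction to "Local-Connectivity ATSP", which our proof bypasses. For completeness, the appendix gives a condensed proof of that reduction, using known ideas.

**Credit.** Using a longest shortest path of a region to pay for detours inside that region appears in the reductions to vertebrate pairs [2, 3]. Routing one unit of LP flow through a terminal for each set and then rounding appears, for disjoint sets, in [1, Section 4]. Assignment problems were used to approximate ATSP in [8]. Deleting vertices and recursing on strongly connected components is familiar from cycle rank [9]. The new observation is that deleting longest shortest paths in this way identifies, in advance, a family of cuts that is enough for connectivity. A single rounding then suffices.

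## 2. Proof of Theorem 1

Let $d(u,v)$ be the distance from $u$ to $v$ in $G$. A path may consist of a single vertex. We use two classical facts:

- (Euler) A connected directed multigraph in which every in-degree equals the corresponding out-degree has an Euler tour.
- (Kőnig) The edges of an $N$-regular bipartite multigraph can be partitioned into $N$ perfect matchings.

### Step 1: partition the vertices into paths

Let $P_0$ be a single vertex, chosen arbitrarily. For $i=1,2,\dots$, as long as some vertex lies on none of $P_0,\dots,P_{i-1}$, do the following.

- Delete the vertices of $P_0,\dots,P_{i-1}$ from $G$. Let $S_i$ be the vertex set of any strongly connected component of the remaining graph.
- Choose $s_i,t_i\in S_i$ so that the distance from $s_i$ to $t_i$ in $G[S_i]$ is as large as possible. Let $P_i$ be a shortest $s_i$–$t_i$ path in $G[S_i]$.

The resulting paths $P_0,\dots,P_k$ partition $V$. For every $i\ge1$ we have:

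**(A)** $d(u,v)\le w(P_i)$ for all $u,v\in S_i$.

**(B)** $S_i$ is disjoint from $P_0,\dots,P_{i-1}$. In particular, $S_i\ne V$.

**(C)** Every closed walk that meets both $S_i$ and $V\setminus S_i$ meets one of $P_0,\dots,P_{i-1}$.

Facts (A) and (B) hold by construction. For (C), a closed walk that avoids $P_0,\dots,P_{i-1}$ lies in a single strongly connected component of the remaining graph.

### Step 2: give each path a successor

For $i,j\in\{1,\dots,k\}$, possibly equal, let $Q_{ij}$ be a cheapest walk in $G$ from $t_i$ to $s_j$ *that visits a vertex outside $S_i$*. Its cost is

$$c_{ij}=\min_{v\notin S_i}\big(d(t_i,v)+d(v,s_j)\big).$$

Find a permutation $\pi$ of $\{1,\dots,k\}$ that minimizes $\sum_i c_{i\pi(i)}$. Fixed points are allowed. Output the multiset union $F$ of the paths $P_i$ and the walks $Q_{i\pi(i)}$, for $i=1,\dots,k$.

### Analysis

**Lemma 2.** *$F$ is a tour.*

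*Proof.* Each cycle of $\pi$ gives a closed walk $P_i\,Q_{i\pi(i)}\,P_{\pi(i)}\cdots$. These closed walks make up $F$, so $F$ is Eulerian.

The closed walk containing $P_i$ also contains $Q_{i\pi(i)}$, so it meets both $S_i$ and $V\setminus S_i$. By (C), it meets some $P_j$ with $j<i$. By induction on $i$, every $P_i$ is connected to $P_0$ in $F$. Since the paths cover $V$, the lemma follows. ∎

**Lemma 3.** $\displaystyle\sum_{i=1}^k c_{i\pi(i)}\le \mathrm{LP}+2\sum_{i=1}^k w(P_i)$.

*Proof.* Let $x$ be a rational optimal solution of the LP, and let $N$ be a positive integer such that $Nx$ is integral. The multigraph with $Nx_e$ copies of each edge $e$ has an Euler tour $W$, of cost $N\cdot\mathrm{LP}$. View $W$ as a cyclic sequence of edge copies.

For each $i$, at least $N$ of these copies leave $S_i$. Choose exactly $N$ of them, and insert a *mark* $i$ immediately before each, at its tail. If several marks precede the same copy, list them in **decreasing** order. The marks cut $W$ into $Nk$ pieces, some of which may have no edges.

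Consider a piece $R$ that runs from a mark $i$, at a vertex $u\in S_i$, to the next mark $j$, at a vertex $v\in S_j$. Walk from $t_i$ to $u$ along a shortest path, follow $R$, and continue from $v$ to $s_j$ along a shortest path. This walk visits a vertex outside $S_i$:

- If $R$ has an edge, then its first edge leaves $S_i$.
- If $R$ has no edge, then both marks precede the same copy. Hence $j<i$, and $s_j\notin S_i$ by (B).

Therefore, by (A),

$$c_{ij}\le w(P_i)+w(R)+w(P_j).\tag{1}$$

Form a bipartite multigraph on two copies of $\{1,\dots,k\}$. For each piece from a mark $i$ to a mark $j$, join the left vertex $i$ to the right vertex $j$ by an edge of cost $c_{ij}$. Each index starts $N$ pieces and ends $N$ pieces, so this multigraph is $N$-regular. Summing (1) over all pieces, its total cost is at most

$$N\Big(\mathrm{LP}+2\sum_i w(P_i)\Big).$$

By Kőnig's theorem it splits into $N$ perfect matchings. The cheapest of them is a permutation that satisfies the claimed bound, and $\pi$ costs no more. ∎

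By Lemmas 2 and 3, $F$ is a tour with

$$w(F)=\sum_i w(P_i)+\sum_i c_{i\pi(i)}\le \mathrm{LP}+3\sum_i w(P_i).$$

Only now do we use the node weights. The paths $P_i$ are vertex-disjoint, so $\sum_i w(P_i)\le f(V)\le\mathrm{LP}$. This gives the cost bound.

The algorithm computes strongly connected components and all-pairs shortest paths at most $n$ times, and solves one assignment problem with fewer than $n$ rows. It is therefore strongly polynomial. The objects $x$, $N$ and $W$ occur only in the analysis. This proves Theorem 1. ∎

## 3. A by-product for general costs

**Theorem 4.** *For arbitrary nonnegative edge costs, a tour of cost at most $11\,\mathrm{LP}$ can be found in polynomial time.*

Unlike Theorem 1, this relies on two published results, which we state first.

A *vertebrate pair* [2, 3] consists of the following data.

- A strongly connected digraph $G$ and a feasible Held–Karp solution $x>0$.
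- A laminar family $\mathcal L$ of vertex sets with weights $y_L>0$. Each $G[L]$ is strongly connected and satisfies $x(\delta^+(L))=1$.
- A closed walk $B$, possibly a single vertex, that meets every non-singleton member of $\mathcal L$.

The cost $w(e)$ is the sum of $y_L$ over the sets $L\in\mathcal L$ that contain exactly one end of $e$. For these costs $x$ is optimal. Put $y_v=y_{\{v\}}$ if $\{v\}\in\mathcal L$, and $y_v=0$ otherwise.

**Reduction** (Traub and Vygen [3]; stated in this form in [5, Theorem 2]). *Suppose that for every vertebrate pair one can find in polynomial time a multiset $F$ such that $B$ and $F$ together form a tour and*

$$w(F)\le2\,\mathrm{LP}+\eta\sum_{v\notin V(B)}2y_v .$$

*Then for every ATSP instance one can find in polynomial time a tour of cost at most $(8+\eta)\mathrm{LP}$.*

List $V$ and the non-singleton members of $\mathcal L$ by nonincreasing size as $L_1=V,L_2,\dots$, and put $r(v)=\max\{i:v\in L_i\}$. The *split graph* $\hat G$ has vertices $v^0,v^1$ for each $v\in V$, and the following edges:

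- $(u^0,v^0)$, of cost $w(u,v)$, for each $(u,v)\in E$ with $r(u)\le r(v)$;
- $(u^1,v^1)$, of cost $w(u,v)$, for each $(u,v)\in E$ with $r(u)\ge r(v)$;
- $(v^1,v^0)$, of cost 0, for each $v\in V$;
- $(v^0,v^1)$, of cost 0, for each $v\in V(B)$.

**Lifting lemma** ([2]; in this form [4, Lemmas 8.4, 8.5 and 8.7]). *One can find in polynomial time a rational circulation $z\ge0$ in $\hat G$ in which the copies of each $e\in E$ carry total flow $x_e$.*

*Proof of Theorem 4.* We achieve $\eta=3$.

Call an edge $(u,v)$ *neutral* if $r(u)=r(v)$. By laminarity, its ends lie in the same non-singleton members of $\mathcal L$, so it costs $y_u+y_v$. Run Step 1 on the graph of neutral edges, with $V(B)$ in place of $P_0$. This gives sets $S_i$ and vertex-disjoint paths $P_i$ with

$$\sum_{i\ge1} w(P_i)\le\sum_{v\notin V(B)}2y_v .$$

Fact (C) now holds for closed walks that consist of neutral edges.

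Since $x(\delta^+(S_i))\ge1$, one of the two copies of $S_i$ in $\hat G$ has outgoing $z$-flow at least $1/2$. Call this copy $\hat S_i$, and let $\hat P_i$ be the copy of $P_i$ inside it. Run Step 2 in $\hat G$ with these sets and paths, setting $c_{ij}=\infty$ if no suitable walk exists.

The proof of Lemma 3 needs only (A), (B) and a rational circulation that sends at least one unit out of each set. (If its support is disconnected, take one Euler tour per component and discard those without marks.) So it applies to $2z$. We obtain closed walks in $\hat G$ of total cost at most $2\,\mathrm{LP}+3\sum_{i\ge1}w(P_i)$. Each $\hat P_i$ lies on one of them that leaves $\hat S_i$. Let $F$ be their projection to $G$, which is Eulerian and has the same cost.

It remains to check connectivity. Suppose that the projection of the closed walk containing $\hat P_i$ avoids $B$. Then the walk never moves from level 0 to level 1. Being closed, it stays on one level. There $r$ is monotone along the walk, and hence constant. So the projection consists of neutral edges and leaves $S_i$. By (C), it meets an earlier path.

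By induction on $i$, every $P_i$ is connected to $B$. Thus $B$ and $F$ form a tour, and the reduction applies with $\eta=3$. ∎

## Appendix. Svensson's general reduction

Nothing above depends on this appendix. The merging step below is Svensson's [1], and the slack and potential are due to Traub and Vygen [4] (see also [5]). We claim only the condensed presentation.

Let the costs $w\ge0$ be arbitrary, and let $\ell:V\to\mathbb R_{\ge0}$. A *subtour* $K$ is a connected Eulerian multi-subgraph, possibly a single vertex. Write $\ell(K)=\ell(V(K))$. A subtour *crosses* a set if it has vertices both inside and outside that set.

**Proposition 5.** *Suppose an oracle takes any partition of $V$ into at least two strongly connected parts. It returns vertex-disjoint subtours $K$, each with $w(K)\le\ell(K)$, such that every part is crossed by one of them. Then a tour of cost at most $5\ell(V)$ can be found in polynomial time with polynomially many oracle calls.*

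Taking $\ell=\alpha\cdot\mathrm{lb}$, in the notation of [1], gives both assertions of [1, Theorem 5.1].

*Proof.* If $\ell(V)=0$, calling the oracle repeatedly on the current components gives a tour of cost 0. Otherwise add $\mu=\ell(V)/(24n)$ to every $\ell(v)$. The oracle remains valid, and now $\ell(V)=25n\mu$. It suffices to find a tour of cost at most $\frac{24}5\ell(V)$ for this new $\ell$.

Define the *slack* $\sigma(H)=2\ell(H)-w(H)$. We keep subtours $H_1,\dots,H_k$, called *seeds*, that partition $V$ and have slacks $\sigma_1\ge\dots\ge\sigma_k\ge2\mu$. Initially they are the single vertices. The *index* $\operatorname{ind}D$ of a subtour $D$ is the least $i$ such that $D$ meets $H_i$. Call $D$ *improving* if

$$\sigma(D)-\ell(D)/6>\sigma_{\operatorname{ind}D}.$$

**Restarts.** Let $D$ be improving, let $I$ index the seeds it meets, and let $i=\min I$. Adding $H_j$ to $D$ changes the slack by $g_j=\sigma_j-2\ell(V(H_j)\cap V(D))$. Form $D^*$ by adding all $H_j$ with $j\in I$ and $g_j>0$. Then

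$$\sigma(D^*)\ge\sigma(D)+\tfrac1{12}\sum_{j\in I}g_j>\sigma_i+\tfrac1{12}\sum_{j\in I}\sigma_j .$$

Hence

$$\sigma(D^*)^{12}\ge\sigma_i^{12}+\sigma_i^{11}\sum_{j\in I}\sigma_j\ge(2\mu)^{12}+\sum_{j\in I}\sigma_j^{12}.$$

Replace the seeds indexed by $I$ with $D^*$ and the leftover single vertices, and restart. The potential $\sum_j\sigma_j^{12}$ rises by at least $(2\mu)^{12}$ and never exceeds $(2\ell(V))^{12}$. So there are at most $(25n)^{12}$ restarts.

**Tests.** Given subtours from one oracle call, let $F_i$ be the union of those of index $i$. We restart if one of these subtours, or some $H_i+F_i$, is improving. Otherwise put $\tau_i=\frac65\sigma_i$. Using $w(K)\le\ell(K)$ and $w(F_i)\le\ell(H_i+F_i)$, the failed tests give

$$w(K)\le\tau_{\operatorname{ind}K}\qquad\text{and}\qquad w(F_i)\le\tfrac{12}5\ell(H_i).$$

Since $w(H_i)+\sigma_i=2\ell(H_i)$, it follows that

$$w(H_i)+w(F_i)+\tau_i\le\tfrac{24}5\ell(H_i).\tag{2}$$

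**Merging.** Consider subtours $Z$ whose vertex set is a union of vertex sets of seeds. Call $Z$ *paid* if $w(Z)+\tau_{\operatorname{ind}Z}\le\frac{24}5\ell(Z)$. Call $Z$ *closed* if no cycle of cost at most $\tau_{\operatorname{ind}Z}$ crosses it, which can be tested by shortest paths. Starting from the seeds, we maintain a partition of $V$ into such subtours, called *parts*. Each part is either a seed or both paid and closed.

While there are at least two parts, call the oracle, discard the subtours that lie inside one part, and run the tests. Suppose there is no restart. If a remaining subtour $K$ has index $i$, then $H_i$ does not lie in a closed part $Z$. Otherwise $K$ would contain a cycle that crosses $Z$ and costs at most $\tau_i\le\tau_{\operatorname{ind}Z}$. So $H_i$ is itself a part whenever $F_i\neq\emptyset$.

Tentatively add all the $F_i$ to the parts. Every resulting component contains at least two parts. It is paid, by summing (2) over its parts that are seeds and the defining inequality over its other parts.

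Let $Z$ be the component of largest index. If $Z$ is not closed, add a crossing cycle of cost at most $\tau_{\operatorname{ind}Z}$. This merges $Z$ with components of smaller index. The merged component is paid, because the reserve $\tau_{\operatorname{ind}Z}$ covers the cycle. Repeat until the component $Z$ of largest index is closed. Then replace the parts inside $Z$ with $Z$, and discard all tentative additions outside $Z$.

Each round preserves the invariant and reduces the number of parts. The last part is a tour that is either paid or a seed. In both cases it costs at most $\frac{24}5\ell(V)$. ∎
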